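\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Ocal}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Instantons on collapsing K3 surfaces]{Spectral cycles, Bott--Chern potentials, and singular sets for instantons on collapsing K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Fukaya's conjecture on adiabatic limits of instantons for the Ricci-flat metrics that collapse an elliptic K3 surface. Along a subsequence, anti-self-dual $SU(r)$ connections of fixed charge have bounded curvature away from finitely many fibres, and converge there to a connection which is flat on the fibres. No assumption is made on the fibration or on the spectral covers. The exceptional fibres, and the limit of the energy over the smooth fibres, are determined by the spectral cycles. The identification of the energy comes from a singular Bott--Chern formula valid on every fibred K\"ahler surface. For a fixed holomorphic bundle it shows that a smooth fibre carries energy in the limit exactly when the bundle is unstable on it, and it computes the amount.
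\end{abstract}
\maketitle

\section{Introduction}

This paper determines where a sequence of instantons degenerates when a K\"ahler surface collapses onto the base of a holomorphic fibration. In brief, the answer can be read off from the restrictions of the underlying holomorphic bundles to the fibres. For elliptic K3 surfaces this leads to a proof of a conjecture of Fukaya. We begin with the analytic and the algebraic background.

Let $\pi:X\to B$ be a holomorphic map with connected fibres from a compact K\"ahler surface onto a curve, and let $B_0$ be its set of regular values. Fix K\"ahler forms $\alpha$ on $B$ and $\omega$ on $X$, with fibres of $\omega$-area one. Call a sequence of K\"ahler metrics $\omega_i$ \emph{adiabatic} if there are $\ep_i\to0$ such that $\omega_i$ is uniformly equivalent to $\pi^*\alpha+\ep_i\omega$ over each compact subset of $B_0$. In such a limit one expects instantons to become holomorphic families of flat connections on the fibres \cite{BJSV}. Convergence theorems of this kind were proved by Dostoglou and Salamon \cite{DS} for mapping cylinders, and by Chen \cite{Chen} and Nishinou \cite{Nish} for products of curves.

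Fukaya \cite{Fuk} conjectured a version for Calabi--Yau manifolds collapsing along a torus fibration. Away from a subset of real codimension two in the base, the curvature should stay bounded and the connections should converge. The limit should be flat on the fibres, and should define a Lagrangian multisection of the dual fibration. The strongest result known to us is that of Datar, Jacob and Zhang \cite{DJZ}; see also \cite{DJ}. They prove these statements for the collapsing Ricci-flat metrics \cite{GW,GTZ} on a projective elliptic K3 surface with a section and with singular fibres of types $I_1$ and $II$, under nondegeneracy assumptions on the spectral covers. Their assumptions exclude sheets that run together in the limit. When this happens the sheets can approach one another at several different rates.

On the algebraic side, let $E\to X$ be a holomorphic bundle whose restriction $E_b$ to the general fibre $X_b$ is semistable. If $b\in B_0$ and $E_b$ is unstable, replace $E$ by the kernel of its map onto the last Harder--Narasimhan quotient of $E_b$, and repeat. This is Langton's procedure \cite{Lan,Fri}, and it ends with a bundle which is semistable on $X_b$. If $Q_1,\dots,Q_\ell$ are the quotients used and $\mu$ is the slope, the \emph{algebraic multiplicity} of $b$ is
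\begin{equation}\label{eq:mult}
m_b(E)=\sum_j\rank Q_j\,\bigl(\mu(E_b)-\mu(Q_j)\bigr).
\end{equation}

Now let $X$ be an elliptic K3 surface, $J\to B$ its Jacobian fibration, and suppose that $\det E$ is trivial. On a smooth fibre, a semistable $E_b$ is an iterated extension of line bundles $q_1(b),\dots,q_r(b)\in J_b$. These points sweep out the spectral cover \cite{FMW}. The \emph{spectral cycle} $\Theta(E)$ is the closure of the spectral cover in $J$, counted with multiplicities, plus $\sum_{b\in B_0}m_b(E)J_b$. Let $Z(E)\subset B_0$ be the set where $E_b$ is unstable, or where the $q_a(b)$ have more coincidences than at a general point. Let $\eta$ be the Betti form of $J$ over $B_0$, which is $dx\wedge dy$ in coordinates $q=x+y\tau$ on the fibres $\C/(\mathbb Z+\mathbb Z\tau)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\pi:X\to B=\mathbb P^1$ be an elliptic K3 surface, and let $\omega_i$ be the Ricci-flat metric in the class of $\pi^*\alpha+\ep_i\omega$, where $\ep_i\to0$. Let $A_i$ be $\omega_i$-anti-self-dual connections on a fixed $SU(r)$ bundle, and $E_i$ the holomorphic bundles they define. After passing to a subsequence, the $E_i$ are semistable on the general fibre, the cycles $\Theta(E_i)$ converge to a cycle $\Theta$, and the sets $Z(E_i)$ converge to a finite set $Z'$. Put
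\[
Z=(B\setminus B_0)\cup Z'\cup\{b\in B_0: J_b\subset\Theta\}.
\]
Then:
\begin{enumerate}[(1)]
\item As measures on $B_0$,
\[
\frac1{8\pi^2}\,\pi_*\bigl(|F_{A_i}|^2_{\omega_i}\,dvol_{\omega_i}\bigr)\longrightarrow\pi_*([\Theta]\wedge\eta).
\]
In particular, the energy concentrating on a smooth fibre $X_b$ is $8\pi^2$ times the multiplicity of $J_b$ in $\Theta$.
\item For each compact $K\subset B\setminus Z$ there is a constant $C$ such that, over $K$,
\[
|F_{A_i}|_\omega\le C,\qquad \bigl|F_{A_i}|_{X_b}\bigr|_\omega\le C\ep_i .
\]
\item Modulo gauge, a further subsequence converges weakly in $L^p_{1,loc}$ on $X\setminus\pi^{-1}(Z)$, for all $p<\infty$, to an integrable connection. Its restriction to each $X_b$, $b\notin Z$, is the direct sum of the flat line bundles given by $\Theta\cap J_b$.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The horizontal part of $\Theta$ is a holomorphic curve. As in \cite{DJZ}, it becomes the special Lagrangian multisection of the conjecture after a hyperk\"ahler rotation.
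\item If $E_i=E$ is fixed, then $Z=(B\setminus B_0)\cup Z(E)$, and (1) and (2) hold without passing to a subsequence.
\item A bound on $|F_{A_i}|_\omega$ over a disc forces the limit in (1) to have bounded density there. So (2) fails near every smooth fibre contained in $\Theta$ or tangent to a branch of $\Theta$.
\item We do not treat Fukaya's conjecture in higher dimensions, and we do not compute the energy absorbed by the singular fibres.
\end{enumerate}
\end{remark}

The method for part (1) is taken from Sibley and Wentworth \cite{SW}. To identify the bubbling cycle of the Yang--Mills flow, they write the difference between a Chern--Weil form and an algebraic cycle as $dd^c$ of a Bott--Chern current, with multiplicities computed in cohomology. We derive a formula of this type on the base of the fibration. The Bott--Chern current is then a nonnegative function, and it tends to zero in the adiabatic limit. This holds for fibres of any genus. Write $F^0$ for the trace-free part of the curvature, and $\Delta(E)=c_1(E)^2/2r-ch_2(E)$.

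\begin{theorem}\label{thm:bc}
Let $\omega_i$ be adiabatic metrics on a fibred K\"ahler surface $\pi:X\to B$. Let $E_i$ be holomorphic bundles of rank $r$ with $\Delta(E_i)$ bounded, carrying $\omega_i$-Hermitian--Einstein metrics $h_i$. For large $i$, the bundle $E_i$ is semistable on all but finitely many fibres, and on $B_0$
\begin{equation}\label{eq:bcmain}
\frac1{8\pi^2}\,\pi_*\bigl(|F^0_{h_i}|^2dvol_{\omega_i}\bigr)=\mathcal W(E_i)+\sum_b m_b(E_i)\,\delta_b+dd^cg_i .
\end{equation}
Here $\mathcal W(E_i)$ is a positive measure without atoms which depends only on $E_i$. The functions $g_i$ are nonnegative and tend to $0$ in $L^1_{loc}(B_0)$.

In particular, if $E_i=E$ is fixed, then the left side converges on $B_0$ to $\mathcal W(E)+\sum m_b(E)\delta_b$.
\end{theorem}

Where the restrictions $E_b$ are stable, $\mathcal W(E)$ is the fibre integral of the Chern--Weil form of the fibrewise projectively flat metric. This is the usual pull-back of the Atiyah--Bott form.

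Section 2 collects what we need about the Donaldson functional, bundles on tori, and the collapsing metrics. Section 3 proves Theorem \ref{thm:bc} and deduces a uniform bound on the degree of the spectral cycles. In Section 4 we reduce the instanton equation to Hitchin's equation, up to an error smaller than every power of $\ep_i$. The degree bound gives a Harnack inequality for the gaps between the sheets, and this lets us estimate the curvature by induction over the scales of the gaps.

\section{Preliminaries}

\subsection{The Donaldson functional and the Dirichlet problem}

Put $dd^c=\frac{\ii}{2\pi}\partial\dbar$. For a hermitian holomorphic bundle $(E,h)$ on $X$ let
\[
\kappa(h)=\frac1{8\pi^2}\tr(F^0_h\wedge F^0_h),\qquad T(h)=\pi_*\kappa(h).
\]
Then $\int_X\kappa(h)=\Delta(E)$, and $\kappa(h)$ depends only on the conformal class of $h$. If $\Lambda F_h^0=0$ for some K\"ahler metric, then $8\pi^2\kappa(h)=|F^0_h|^2dvol\geq0$.

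Suppose that $\det h=\det k$. Choose a path $h_t$ from $k$ to $h$ with constant determinant, and set
\[
R(h,k)=\frac{\ii}{2\pi}\int_0^1\tr\bigl(h_t^{-1}\dot h_t\,F^0_{h_t}\bigr)\,dt,\qquad M_b(h,k)=\int_{X_b}R(h,k).
\]
The Donaldson functional $M_b$ is independent of the path, satisfies the cocycle rule, and is convex in $h$ along geodesics \cite{Don85}. The Bott--Chern formula $\kappa(h)-\kappa(k)=dd^cR(h,k)$ gives, over $B_0$,
\begin{equation}\label{eq:bc}
T(h)-T(k)=dd^cM(h,k).
\end{equation}

On a compact K\"ahler manifold with nonempty boundary, every metric on a holomorphic bundle along the boundary extends to a solution of $\Lambda F=0$ \cite{Don92}. The same is true on a closed disc for Hitchin's equation
\begin{equation}\label{eq:hit}
F_H+[f,f^*]\,dz\wedge d\bar z=0,
\end{equation}
where $f$ is a holomorphic endomorphism \cite{Don92,LM}.

For two metrics let $S=h^{-1}k$ and $\sigma=\tr S+\tr S^{-1}-2r$. Let $\square=\ii\Lambda\partial\dbar$ and $\mathsf e=|\Lambda F_h|_h+|\Lambda F_k|_k$. By \cite[Lemma 3.1]{Sim88},
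\begin{equation}\label{eq:sigma}
\square\sigma\ge|S^{-1/2}\partial_hS|^2-C(\sigma+2r)\mathsf e,\qquad \square\log(\sigma+2r)\ge-C\mathsf e .
\end{equation}
The second inequality also holds for Higgs bundles, with $F$ replaced by the left side of \eqref{eq:hit}.

\subsection{The excess of a metric along a fibre}

For $b\in B_0$ define the \emph{excess}
\[
g_h(b)=\sup_k M_b(h,k)\in[0,\infty],
\]
where $k$ runs over the metrics on $E_b$ with $\det k=\det h$. It depends only on the conformal class of $h$ on $E_b$.

\begin{lemma}\label{lem:gap}
Given $r$ and a compact set $K\subset B_0$, there are $\delta,\beta,C>0$ with the following property. If $b\in K$ and a hermitian holomorphic bundle of rank $r$ on $X_b$ satisfies $\|F_h^0\|_{L^2(X_b,\omega)}<\delta$, then $g_h(b)\le C\|F^0_h\|_{L^2}^{\beta}$.
\end{lemma}

\begin{proof}
Fix one fibre, and for a $PU(r)$ connection $A$ on it write $u=\ii\Lambda F_A$. Near a flat connection in $L^2_1$, R\aa de's {\L}ojasiewicz inequality \cite{Rade} gives
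\begin{equation}\label{eq:loj}
\|d_Au\|_{L^2}\ge c\|u\|_{L^2}^{2\vartheta}\qquad\text{for some }\vartheta\in(\tfrac12,1).
\end{equation}
By Uhlenbeck compactness, a sequence with $\|u\|_{L^2}\to0$ subconverges in $L^2_1$, modulo gauge, to a flat connection. So \eqref{eq:loj} holds with fixed constants whenever $\|u\|_{L^2}<\delta$. Symplectic parallel transport identifies the fibres over $K$ by area preserving maps of bounded distortion. These maps preserve $u$ and change $\|d_Au\|$ by a bounded factor. Hence the constants are uniform over $K$.

Run the heat flow $h_t^{-1}\dot h_t=-u_t$ from $h_0=h$, where $u_t=\ii\Lambda F^0_{h_t}$. It exists for all time \cite{Don85}. The function $e(t)=\|u_t\|^2_{L^2}$ satisfies $-e'\ge ce^{2\vartheta}$ by \eqref{eq:loj}. Therefore
\[
2\pi M_b(h,h_t)=\int_0^te\le\int_0^\infty e\le Ce(0)^{2-2\vartheta}.
\]
Since $e$ is decreasing and integrable, $te(t)\to0$. For fixed $k$, let $d$ be the $L^2$ distance between metrics. Convexity gives
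\[
2\pi M_b(h_t,k)\le e(t)^{1/2}d(h_t,k)\le e(t)^{1/2}\Bigl(d(h,k)+\int_0^te^{1/2}\Bigr),
\]
and the right side tends to $0$ by the Cauchy--Schwarz inequality. The lemma follows from the cocycle rule.
\end{proof}

\subsection{Semistable bundles on tori}\label{sec:tori}

Suppose that the fibres have genus one. Over a small disc $D\subset B_0$ write $Y=\pi^{-1}(D)=(D\times\C)/\Gamma_z$, where $\Gamma_z=\mathbb Z+\mathbb Z\tau(z)$. Write the fibre coordinate as $w=s+t\tau(z)$. Translation in $(s,t)$ is a holomorphic action of $T^2$ on $Y$. Put
\[
\theta=\partial t=\frac{ds+\tau\,dt}{2\ii\,\im\tau}.
\]
In the coordinates $(z,s,t)$ we have
\[
\dbar u=u_{\bar z}\,d\bar z+(\partial_t-\tau\partial_s)u\;\bar\theta,\qquad ds\wedge dt=2\ii\,\im\tau\;\theta\wedge\bar\theta .
\]
The form $d\theta=-d\bar\theta$ is a combination of $dz\wedge\bar\theta$ and $d\bar z\wedge\theta$.

For a matrix valued function $\Psi$ on $T^2$ let $P_{\tau,\Psi}=\partial_t-\tau\partial_s+2\pi\ii\,\Psi$. We identify $q\in\C/\Gamma_z=J_z$ with the line bundle defined by $P_{\tau,q}$. By Atiyah's classification \cite{Ati}, every semistable bundle of degree zero is defined by a constant $\Psi$, whose eigenvalues are any chosen lifts of the distinct points among the $q_a$. Call two constant matrices \emph{nonresonant} if no eigenvalue of one differs from an eigenvalue of the other by a nonzero lattice element.

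\begin{lemma}\label{lem:torus}
\begin{enumerate}[(i)]
\item If $\Psi,\Psi'$ are nonresonant, every matrix function intertwining $P_{\tau,\Psi}$ and $P_{\tau,\Psi'}$ is constant.
\item Let $\Psi_0$ be nonresonant with itself for $\tau_0$. For $(\tau,\Xi)$ near $(\tau_0,\Psi_0)$ in $\C\times C^{2,1/2}$, there are $G\in C^{3,1/2}$ and a constant $\Psi$ with $G^{-1}P_{\tau,\Xi}G=P_{\tau,\Psi}$. They depend holomorphically on $(\tau,\Xi)$, and equal $1$ and $\Psi_0$ at $(\tau_0,\Psi_0)$.
\item Let $\tau$ and the constant matrix $\Psi$ range over compact sets, with the differences of eigenvalues of $\Psi$ bounded away from the nonzero lattice elements. Then for all $U$ of mean zero,
\[
\|(\partial_t-\tau\partial_s)U+2\pi\ii\,[\Psi,U]\|_{L^2}\ge c\|U\|_{L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the Fourier mode $e^{2\pi\ii(ms+nt)}$ the operator in question is a multiple of $U\mapsto(n-m\tau)U+\Psi U-U\Psi'$. This is invertible for $(m,n)\ne(0,0)$, uniformly so in case (iii). That proves (i) and (iii). For (ii) apply the holomorphic implicit function theorem, with $G-1$ of mean zero. The variation of $G$ accounts for the nonzero modes, and that of $\Psi$ for the zero mode.
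\end{proof}

Let $E$ have semistable fibres of degree zero over $D$. A \emph{window} for $E$ is a union $\mathcal U\subset\C$ of finitely many open discs of a small radius $\delta$, with disjoint closures, such that:
\begin{itemize}
\item every $q_a(z)$, $z\in D$, has a lift in $\mathcal U$;
\item $\mathcal U-\mathcal U$ stays at distance at least $\delta$ from $\Gamma_z\setminus\{0\}$ for $z\in D$.
\end{itemize}
After shrinking $D$ about a point $b$, a window exists: centre the discs at one lift of each distinct point among the $q_a(b)$.

\begin{lemma}\label{lem:higgs}
Given a window, there is a holomorphic endomorphism $\Phi$ of a trivial bundle $W\to D$, with eigenvalues in $\mathcal U$, such that $E|_Y\cong(\pi^*W,\ \dbar+2\pi\ii\,\Phi\,\bar\theta)$.
\end{lemma}

\begin{proof}
Fix $z_0$, and choose a frame of $E_{z_0}$ in which the operator is $P_{\tau(z_0),\Psi_0}$, with $\Psi_0$ constant and with eigenvalues in $\mathcal U$. Extend it to a smooth frame near $X_{z_0}$ which is holomorphic along the discs $\{(s,t)=\mathrm{const}\}$. In this frame $\dbar_E=\dbar+2\pi\ii\,\Xi\,\bar\theta$, and integrability says that $\Xi$ is holomorphic in $z$. By Lemma \ref{lem:torus}(ii) we can make $\Xi$ constant along the fibres near $z_0$. By (i), two such frames differ by a holomorphic function of $z$. They therefore define a holomorphic bundle $W$ on $D$, necessarily trivial, with an endomorphism $\Phi$.
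\end{proof}

In this model $T^2$ acts holomorphically on $E|_Y$, and the invariant metrics are the pull-backs of metrics $H$ on $W$. The Chern connection of $\pi^*H$ is $\nabla_H+2\pi\ii(\Phi\bar\theta+\Phi^*\theta)$. Its curvature is
\begin{equation}\label{eq:curv}
F_H+4\pi^2[\Phi,\Phi^*]\,\theta\wedge\bar\theta+2\pi\ii\bigl(\partial_H\Phi\wedge\bar\theta+\dbar\Phi^*\wedge\theta+(\Phi^*-\Phi)\,d\theta\bigr).
\end{equation}

\subsection{The collapsing Ricci-flat metrics}

Let $\omega_i$ be as in Theorem \ref{thm:main}, and write $\ep=\ep_i$. We use the following estimate of Gross, Tosatti and Zhang \cite[\S4]{GTZ}, extended to nonprojective manifolds by Hein and Tosatti \cite{HT}.

\smallskip
\noindent$(*)$ \emph{The pull-backs of $\omega_i$ under $(z,\zeta)\mapsto(z,\zeta/\sqrt\ep)$ are uniformly equivalent to the Euclidean metric, and bounded in every $C^k$, on compact subsets of $D\times\C$.}
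\smallskip

This statement is unaffected by translating $w$ by a fixed holomorphic function of $z$. It implies that the $\omega_i$ are adiabatic, and that the metrics $\ep^{-1}\omega_i$ have uniformly bounded geometry over compact subsets of $B_0$. The notation $O(\ep^\infty)$ means $O(\ep^N)$ for every $N$, uniformly over compact subsets of $D$.

\begin{lemma}\label{lem:metric}
After a translation of $w$ independent of $i$, we have $\gamma^*\omega_i=\bar\omega_i+O(\ep^\infty)$ in every $C^k$, uniformly in $\gamma\in T^2$, where
\[
\bar\omega_i=a_i(z)\tfrac{\ii}2dz\wedge d\bar z+\ep\,ds\wedge dt,\qquad a_i=c_i|\varpi(z)|^2\im\tau+O(\ep^\infty).
\]
Here $\varpi$ is holomorphic and nowhere zero, and the $c_i$ lie between two positive constants.
\end{lemma}

\begin{proof}
In the coordinates $(z,\zeta)$, the $T^2$ action is generated by $\sqrt\ep$ times two fixed vector fields. By $(*)$, the derivatives of order $N$ of $\gamma\mapsto\gamma^*\omega_i$ are $O(\ep^{N/2})$ in these coordinates. Hence this function differs from its mean $\bar\omega_i$ by $O(\ep^\infty)$.

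Averaging the equation $\omega_i=\pi^*\alpha+\ep\omega+dd^c\varphi_i$ shows that $\bar\omega_i-\ep\bar\omega$ is pulled back from $D$, where $\bar\omega$ is the mean of $\omega$. Since $\bar\omega$ is closed and invariant, it equals $d(s+\mu_1(z))\wedge d(t+\mu_2(z))$ modulo a pull-back, for some real functions $\mu_1,\mu_2$. The surface $s+\mu_1=t+\mu_2=0$ is $\bar\omega$-orthogonal to the fibres, so it is a holomorphic section. Take it as the origin of $w$. This gives the form of $\bar\omega_i$.

Finally, write the holomorphic volume form as $\Omega=\varpi(z)\,dz\wedge dw$. The formula for $a_i$ follows because $\omega_i^2$ is a constant multiple of $\Omega\wedge\bar\Omega$, with constant comparable to $\ep$.
\end{proof}

\section{A singular Bott--Chern formula on the base}

\subsection{Statement of results}

In this subsection and the next, the fibres have arbitrary genus.

\begin{proposition}\label{prop:key}
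Let $(E,h)$ be a hermitian holomorphic bundle on $X$ such that $g_h$ is finite at some point. Then $g_h\in L^1_{loc}(B_0)$, and $\Tcal(E)=T(h)-dd^cg_h$ is a positive measure on $B_0$ which does not depend on $h$. Moreover:
\begin{enumerate}[(i)]
\item If $v$ is a local potential of $T(h)$, then $v-g_h$ is subharmonic.
\item $\Tcal(E)=\mathcal W(E)+\sum_bm_b(E)\delta_b$, where $\mathcal W(E)$ has no atoms and the sum runs over the unstable smooth fibres. For these, $m_b(E)\ge1/r$.
\item If $\kappa(h)\ge0$, then $\Tcal(E)$ has mass at most $\Delta(E)$.
\end{enumerate}
\end{proposition}

We first deduce Theorem \ref{thm:bc}.

\begin{proof}[Proof of Theorem \ref{thm:bc}]
The left side of \eqref{eq:bcmain} is $T(h_i)$, a positive measure of bounded mass. Put $g_i=g_{h_i}$, and let $D$ be a disc with closure in $B_0$. Over $D$ the vertical curvature satisfies $|F^0|_{X_b}|_\omega\le C\ep_i|F^0|_{\omega_i}$, and $dvol_{\omega_i}\ge c\,\ep_i\,dvol_\omega$. Hence
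\[
\int_D\|F^0_{h_i}|_{X_b}\|^2_{L^2(X_b,\omega)}\,\alpha\le C\ep_i .
\]
By Lemma \ref{lem:gap}, $g_i\to0$ in measure on $D$. In particular Proposition \ref{prop:key} applies for large $i$. It gives \eqref{eq:bcmain}, and shows that there are finitely many unstable fibres.

Let $v_i$ be the logarithmic potential of $T(h_i)|_D$. These functions are uniformly bounded above on $D$, and any subsequence has a further subsequence converging in $L^1(D)$ to some $v$. The functions $v_i-g_i$ are subharmonic and uniformly bounded above, and along this subsequence they converge to $v$ in measure. By compactness for subharmonic functions they converge to $v$ in $L^1_{loc}$. Thus $g_i\to0$ in $L^1_{loc}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

For a metric $k$ with $\det k=\det h$, put $v_k=v-M(h,k)$. Then $dd^cv_k=T(k)$ by \eqref{eq:bc}. The function
\[
v_\infty=v-g_h=\inf_kv_k
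\]
is upper semicontinuous.

\smallskip
\emph{Step 1: $v_\infty$ is subharmonic.} The argument is a form of the minimum principle for plurisubharmonic functions. Let $D$ be a closed disc and $\varphi$ a continuous function on $\partial D$ with $\varphi>v_\infty$. Near each point of $\partial D$ there is a metric $k$ with $v_k<\varphi$. Two such metrics can be patched by the geodesic interpolation $k_1(k_1^{-1}k_2)^\chi$, where $\chi$ is a cut-off function on the base. By convexity this preserves the inequality. So there is one smooth metric $k$ over $\partial D$ with $v_k<\varphi$.

Solve the Dirichlet problem for $\Lambda_\omega F=0$ on $\pi^{-1}(D)$ with boundary value $k$, and rescale the solution conformally to have determinant $\det h$. The result $k'$ has $\kappa(k')\ge0$, so $v_{k'}$ is subharmonic. At the centre of $D$, therefore, $v_\infty\le v_{k'}$ is at most the mean of $\varphi$. Letting $\varphi$ decrease to $v_\infty$ gives the mean value inequality.

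Since $B_0$ is connected and $g_h\not\equiv\infty$, we obtain (i), local integrability, and positivity. Independence of $h$ follows from \eqref{eq:bc} and conformal invariance.

\smallskip
\emph{Step 2: semistable fibres carry no atom.} Suppose that $E_b$ is semistable. It has metrics with $\|F^0\|_{L^2}$ arbitrarily small: put Narasimhan--Seshadri metrics on the Jordan--H\"older factors and scale down the extension classes. Extend such a metric to a metric $k$ near $X_b$, with $\det k=\det h$. By Lemma \ref{lem:gap}, $g_k$ is bounded near $b$. Hence $v_\infty=v_k-g_k$ is bounded near $b$, and $\Tcal(E)$ has no atom there.

\smallskip
\emph{Step 3: the multiplicities.} Suppose that $E_b$ is unstable. Let $Q$ be its last Harder--Narasimhan quotient, and $E'=\ker(E\to Q)$, which is locally free. Since $X_b$ has trivial normal bundle, $Q$ has Chern character $\rank Q\,[X_b]+\deg Q\,[\mathrm{pt}]$ as a sheaf on $X$. Thus
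\[
\Delta(E)-\Delta(E')=\rank Q\,\bigl(\mu(E_b)-\mu(Q)\bigr)\ge1/r .
\]
Choose a metric $h'$ on $E'$ which equals $h$ outside the preimage of a small disc about $b$. Then $T(h)-T(h')$ and $g_h-g_{h'}$ are supported in this disc. So $\Tcal(E)-\Tcal(E')$ has total mass $\Delta(E)-\Delta(E')$. Away from $b$ the bundles agree, so this measure is supported at $b$. Therefore
\[
\Tcal(E)=\Tcal(E')+\rank Q\,\bigl(\mu(E_b)-\mu(Q)\bigr)\,\delta_b .
\]
Repeat with $E'$. All the measures $\Tcal$ are positive, so the process stops, and it can only stop at a bundle which is semistable on $X_b$. Step 2 and \eqref{eq:mult} now give (ii).

\smallskip
\emph{Step 4: the mass.} If $\kappa(h)\ge0$, then $T(h)$ has a subharmonic potential $v$ near each critical value of $\pi$. On the punctured disc $v-g_h$ is subharmonic and bounded above, so it extends as a subharmonic function. Hence $g_h\in L^1(B)$, and $T(h)-dd^cg_h$ is a positive measure on $B$ of mass $\Delta(E)$. This proves (iii). \qed

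\subsection{The spectral cycle}

From now on $X$ is an elliptic K3 surface. Its Jacobian $J$ is projective. Fix an ample class $L$ on $J$, and let $o$ be the zero section.

\begin{proposition}\label{prop:spectral}
Let $E$ be a bundle of rank $r$ with trivial determinant, which is semistable on the general fibre and is Hermitian--Einstein for some K\"ahler metric. Then $\Theta(E)$ is an effective analytic cycle on $J$, and
\begin{equation}\label{eq:betti}
\Tcal(E)=\pi_*([\Theta(E)]\wedge\eta)\quad\text{on }B_0 .
\end{equation}
Both $L\cdot\Theta(E)$ and the cardinality of $Z(E)$ are bounded in terms of $X$, $r$ and $c_2(E)$.
\end{proposition}

\begin{proof}
The surface $X$ has no multiple fibres. So near any point of $B$ it has a section $\Sigma$, which identifies $X$ with $J$ there. Consider the evaluation map $\pi^*\pi_*E(\Sigma)\to E(\Sigma)$ between bundles of rank $r$. On a smooth fibre where $E$ is semistable, its determinant has divisor $\sum q_a$; this follows from the filtration by line bundles (cf.\ \cite{FMW}). So the closure of the spectral cover is analytic. The $m_b(E)$ are integers because $\mu(E_b)=0$, and finitely many are nonzero by Proposition \ref{prop:key}.

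The two sides of \eqref{eq:betti} have the same atoms by Proposition \ref{prop:key}(ii). It is therefore enough to compare them off a discrete set, on discs where Lemma \ref{lem:higgs} applies and the eigenvalues $q_a=x_a+y_a\tau$ of $\Phi$ are holomorphic. Choose a holomorphic frame of $W$ in which $\Phi$ is triangular. Choose constant diagonal metrics $H_\nu$ for which, in unitary frames, the off-diagonal part of $\Phi$ tends to zero. By \eqref{eq:curv} the curvatures converge smoothly to the diagonal matrix with entries
\[
F_a=2\pi\ii\,(dx_a\wedge dt-dy_a\wedge ds).
\]
These forms vanish on the fibres, so the excess tends to zero locally uniformly by Lemma \ref{lem:gap}. Their sum is zero because $\det E$ is trivial. Hence
\[
\Tcal(E)=\frac1{8\pi^2}\sum_a\pi_*(F_a\wedge F_a)=\sum_adx_a\wedge dy_a,
\]
which is \eqref{eq:betti}.

An irreducible curve $\Gamma\subset J$ of degree $d>0$ over $B$ defines a closed point of the generic fibre. The integral of $\eta$ over the part of $\Gamma$ above $B_0$ is $d$ times the canonical height of this point relative to $o$ \cite{CDMZ,GV}. The canonical height differs from the Weil height by a bounded function, and $o$ is ample on the generic fibre. Thus
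\[
L\cdot\Gamma\le C_J\Bigl(d+\int_\Gamma\eta\Bigr).
\]
Together with \eqref{eq:betti} and Proposition \ref{prop:key}(iii), this bounds $L\cdot\Theta(E)$ and the number of unstable fibres.

The same bound applies to $\End E$, whose spectral points are the differences $q_a-q_{a'}$. At a semistable point of $Z(E)$, the section $o$ meets another horizontal component of $\Theta(\End E)$. The number of such points is bounded by the degree bound.
\end{proof}

The global degree bound has the following local consequence.

\begin{lemma}\label{lem:harnack}
Let $E$ be as in Proposition \ref{prop:spectral}, and let $D$ be a disc disjoint from $Z(E)$, with a window $\mathcal U$ of sufficiently small radius. Then the eigenvalues $q_a$ of $\Phi$ are holomorphic functions on $D$. On each $D'\Subset D$,
\[
\Bigl|\frac{d}{dz}(q_a-q_{a'})\Bigr|\le K\,|q_a-q_{a'}|,
\]
where $K$ depends only on $X$, $r$, $c_2(E)$, $\mathcal U$, $D$ and $D'$.
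\end{lemma}

\begin{proof}
The number of coincidences among the eigenvalues is constant on $D$. So the eigenvalues are holomorphic, and each difference $p=q_a-q_{a'}$ vanishes either identically or nowhere. Assume the latter. Cauchy's estimate bounds $p'$ on $D'$. This suffices if $q_a$ and $q_{a'}$ lie in different discs of the window.

Otherwise $|p|<2\delta$. Let $\xi$ be the $x$-coordinate of a Weierstrass model of $J$, in an affine chart of $B$ containing $\overline D$. It is a rational function on $J$, and over $D$ it is a nowhere zero multiple of $\wp(q;\tau(z))$. For small $\delta$ we can therefore write
\[
\psi(z):=1/\xi(z,p(z))=p(z)^2\,G(z,p(z)),
\]
where $G$ is a fixed nowhere zero holomorphic function. The graph of $p$ lies in $\Theta(\End E)$, which has bounded degree. So either $\psi$ is constant, or it takes each value a bounded number of times.

By Bloch's theorem, if $|\psi'/\psi|$ were large at a point of $D'$, then the image of $\log\psi$ would contain a large disc, and $\psi$ would take some value many times. Thus $\psi'/\psi$ is bounded on $D'$, and so is $p'/p$.
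\end{proof}

\section{Curvature estimates away from the singular set}

\subsection{An estimate for Hitchin's equation}

The first two steps of the next proof are Simpson's main estimate \cite{Sim90} and the exponential decoupling of Simpson and Mochizuki \cite{Moc16}. We iterate them by means of the Dirichlet problem, so that no lower or upper bound on the gaps between the eigenvalues is needed.

\begin{proposition}\label{prop:hitchin}
Let $(W,f,H)$ be a solution of \eqref{eq:hit} of rank $r$ on the unit disc. Suppose that the eigenvalues of $f$ are holomorphic functions $\lambda_a$ with
\[
|\lambda_a'-\lambda_{a'}'|\le K|\lambda_a-\lambda_{a'}|\qquad\text{for all }a,a'.
\]
Then $|[f,f^*]|_H\le C(r,K)$ at the origin.
\end{proposition}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. Constants depend only on $r$ and $K$. Subtracting a scalar from $f$, we may assume that $\lambda_1=0$. Let $m=\max|\lambda_a(0)-\lambda_{a'}(0)|$. By hypothesis, each $|\lambda_a-\lambda_{a'}|$ stays within a factor $e^K$ of its value at the origin. So the eigenvalues are bounded by $e^Km$. Simpson's estimate, in the form of \cite[Proposition 2.1]{Moc16}, then gives
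\[
|f|_H\le C(1+m)\qquad\text{on }|z|\le3/4 .
\]
If $m\le1$ we are done, so assume that $m>1$.

The eigenvalues split into two nonempty groups which are at distance at least $m/r$ at the origin, and hence at least $cm$ on the disc. Let $W=W_1\oplus W_2$ be the corresponding holomorphic decomposition, and $P$ the projection onto $W_1$. Since $f/m$ is bounded and has a definite spectral gap, $|P|_H\le C$ on $|z|\le3/4$. With respect to $W_1\oplus W_1^\perp$, write
\[
f=\begin{pmatrix}f_1&b\\0&f_2\end{pmatrix},\qquad P=\begin{pmatrix}1&N\\0&0\end{pmatrix}.
\]
The relation $[f,P]=0$ reads $b=f_1N-Nf_2$, so the spectral gap gives $|b|\ge cm|N|$. The lower left block of $[f^*,P]$ is $b^*$. Since $|P|^2=\rank W_1+|N|^2$, the Bochner formula and \eqref{eq:hit} yield
\[
\partial_z\partial_{\bar z}|N|^2=|\nabla_zP|^2+|[f^*,P]|^2\ge cm^2|N|^2 .
\]
By the maximum principle, $|N|\le Ce^{-cm}$ on $|z|\le1/2$.

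On $|z|\le1/2$ solve \eqref{eq:hit} for each $(W_j,f|_{W_j})$, with boundary value $H|_{W_j}$. The direct sum $H'$ of the two solutions is a solution for $(W,f)$. On the boundary it agrees with $H$ up to a factor $1+O(e^{-cm})$. By \eqref{eq:sigma} the same is true in the interior. Therefore
\[
[f,f^{*H}]=[f,f^{*H'}]+O(m^2e^{-cm}).
\]
At the origin the first term on the right is bounded by the inductive hypothesis, applied after rescaling the disc. The second is bounded as well.
\end{proof}

\subsection{Dimensional reduction}\label{sec:red}

We now work in the setting of Theorem \ref{thm:main}. By Theorem \ref{thm:bc} and Proposition \ref{prop:spectral}, the $E_i$ are generically semistable for large $i$. Along a subsequence, $\Theta(E_i)\to\Theta$ and $Z(E_i)\to Z'$ with $Z'$ finite. Since $\eta$ is smooth over $B_0$, the same two results give
\begin{equation}\label{eq:limit}
T(h_i)=\pi_*([\Theta(E_i)]\wedge\eta)+dd^cg_i\longrightarrow\pi_*([\Theta]\wedge\eta)\quad\text{on }B_0 .
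\end{equation}

Fix $b\notin Z$ and a small disc $D$ about $b$ whose closure misses $Z$. For large $i$, $D$ misses $Z(E_i)$. The cycle $\Theta$ has no vertical component over $\overline D$. So, after shrinking $D$, small discs about lifts of the points of $\Theta\cap J_b$ form a common window $\mathcal U$ for the $E_i$. Let $(W_i,\Phi_i)$ be given by Lemma \ref{lem:higgs}, in the coordinates of Lemma \ref{lem:metric}. Let $\bar h_i=\pi^*H_i$ be the average of $h_i$ over $T^2$.

The next result says that the instantons are invariant to infinite order. Compare the reduction of doubly periodic instantons at infinity in \cite{Moc14}.

\begin{proposition}\label{prop:reduce}
We have $|\Phi_i|_{H_i}\le C$, and
\[
\bar h_i=h_i(1+O(\ep^\infty)),\qquad F_{\bar h_i}=F_{h_i}+O(\ep^\infty).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the scale of the fibres.} The limit in \eqref{eq:limit} has no atom in $\overline D$. So the energy of $A_i$ on $\omega_i$-balls of radius comparable to $\sqrt\ep$, centred over $D$, tends to zero uniformly. Uhlenbeck's small energy estimate \cite[\S4.4]{DK}, applied to $\ep^{-1}\omega_i$, gives
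\begin{equation}\label{eq:small}
\ep^{1+k/2}\,|\nabla^kF_{A_i}|_{\omega_i}\longrightarrow0\qquad\text{uniformly over }D,\ \text{for all }k .
\end{equation}

\emph{Step 2: a normal form on each fibre.} We claim that each $W_{i,z}$ has a basis in which $\Phi_i(z)$ is bounded and the matrix of $h_i|_{X_z}$ tends to $1$ in $C^1(T^2)$, uniformly in $z\in D$. It suffices to prove this along a subsequence of any sequence of points $z_i$.

By \eqref{eq:small} and Uhlenbeck compactness, the restrictions $A_i|_{X_{z_i}}$ subconverge smoothly, modulo gauge, to a flat connection. In suitable unitary frames their $\dbar$-operators are thus $P_{\tau(z_i),\Xi_i}$, where $\Xi_i\to\Psi_0$ and $\Psi_0$ is constant and diagonal. Multiplying the frame by characters of $T^2$ changes the entries of $\Psi_0$ by arbitrary lattice elements. So we may take $\Psi_0$ to be nonresonant with itself.

Lemma \ref{lem:torus}(ii) now gives $G_i\to1$ and constant matrices $\Psi_i\to\Psi_0$ defining $E_i|_{X_{z_i}}$. In particular, modulo the lattice, the entries of $\Psi_0$ are the limits of the points $q_a(z_i)$ of $E_i$. We may therefore choose the frames so that these entries lie in $\overline{\mathcal U}$, and apply the lemma again. Then $\Psi_i$ and $\Phi_i(z_i)$ are nonresonant. By Lemma \ref{lem:torus}(i), the frame in which the operator is $P_{\tau(z_i),\Psi_i}$ is a basis of $W_{i,z_i}$. In this basis $\Phi_i(z_i)=\Psi_i$ and $h_i=G_i^*G_i$. This proves the claim, and with it the bound on $|\Phi_i|_{H_i}$.

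\smallskip
\emph{Step 3: decay.} For $\gamma\in T^2$ put $S=h_i^{-1}\gamma^*h_i$, and let $\sigma$ be as in \eqref{eq:sigma}. By Step 2, $S\to1$ uniformly, so $\sigma$ is comparable to $|S-1|^2$. The metric $\gamma^*h_i$ is Hermitian--Einstein for $\gamma^*\omega_i$. By Lemma \ref{lem:metric} and \eqref{eq:small}, its mean curvature for $\omega_i$ is $O(\ep^\infty)$. So \eqref{eq:sigma} gives
\begin{equation}\label{eq:sub}
\square_{\omega_i}\sigma\ge\tfrac12|\dbar_ES|^2_{\omega_i}-O(\ep^\infty).
\end{equation}

In the basis of Step 2 we have $S-1=h_i^{-1}U$ on a fibre, where $U=\gamma^*h_i-h_i$ has mean zero. As $h_i\to1$ in $C^1(T^2)$, Lemma \ref{lem:torus}(iii) implies
\[
\int_{X_z}|\dbar_ES|^2_{\omega_i}\,ds\,dt\ge\frac c\ep\int_{X_z}\sigma\,ds\,dt .
\]
Multiply \eqref{eq:sub} by a cut-off function $\chi(z)\geq0$ and integrate by parts. The function $\square_{\omega_i}\chi$ is bounded, and $\ep^{-1}dvol_{\omega_i}$ is comparable to $dvol_\omega$. We obtain, for discs $D'\Subset D''\Subset D$,
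\[
\int_{\pi^{-1}(D')}\sigma\,dvol_\omega\le C\ep\int_{\pi^{-1}(D'')}\sigma\,dvol_\omega+O(\ep^\infty).
\]
Iterating over nested discs shows that the left side is $O(\ep^\infty)$. Now apply the mean value inequality for \eqref{eq:sub} on balls of radius comparable to $\sqrt\ep$. It loses only a fixed power of $\ep$, so $\sigma=O(\ep^\infty)$ pointwise, uniformly in $\gamma$.

\smallskip
\emph{Step 4: derivatives.} Work on a small ball of fixed radius for $\ep^{-1}\omega_i$. By \eqref{eq:small}, there is a holomorphic frame in which $h_i^{\pm1}$ is bounded in every $C^k$ (see \cite[Ch.~2]{DK}). There is another such frame for $\gamma^*h_i$. The two metrics are uniformly equivalent, so the holomorphic transition matrix is bounded, and hence bounded in every $C^k$ on a smaller ball. Thus $\gamma^*h_i$ is bounded in every $C^k$ in the first frame. Interpolation with Step 3 gives $\gamma^*h_i-h_i=O(\ep^\infty)$ in $C^2$. Averaging over $\gamma$ completes the proof.
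\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Part (1) is \eqref{eq:limit}. For part (2) it suffices to work near a point $b\notin Z$, with the notation of Section \ref{sec:red}.

We have $F_{h_i}\wedge\omega_i=0$. By Lemma \ref{lem:metric}, \eqref{eq:small} and Proposition \ref{prop:reduce}, it follows that $F_{\bar h_i}\wedge\bar\omega_i=O(\ep^\infty)$. The last group of terms in \eqref{eq:curv} has zero wedge product with $\bar\omega_i$. The remaining terms give
\[
F_{H_i}+\frac{\pi^2a_i}{\ep\,\im\tau}\,[\Phi_i,\Phi_i^*]\,dz\wedge d\bar z=O(\ep^\infty).
\]
Put $f_i=\pi(c_i/\ep)^{1/2}\varpi\,\Phi_i$. Then $|f_i|_{H_i}\le C\ep^{-1/2}$, and by Lemma \ref{lem:metric}
\begin{equation}\label{eq:approx}
F_{H_i}+[f_i,f_i^*]\,dz\wedge d\bar z=O(\ep^\infty).
\end{equation}

On a closed disc $D'\subset D$ about $b$, let $H_i'$ solve \eqref{eq:hit} for $f_i$ with boundary value $H_i$. By \eqref{eq:sigma} and the maximum principle, $H_i'=H_i(1+O(\ep^\infty))$. The eigenvalues of $f_i$ are the products of the $q_a$ with $\varpi$ and a common constant. By Lemma \ref{lem:harnack}, they satisfy the hypothesis of Proposition \ref{prop:hitchin} with $K$ independent of $i$. Hence $[f_i,f_i^{*H_i'}]$ is uniformly bounded near $b$. The same then holds for $[f_i,f_i^{*H_i}]$. With \eqref{eq:approx}, this gives near $b$
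\[
|F_{H_i}|\le C,\qquad |[\Phi_i,\Phi_i^*]|\le C\ep,\qquad|\Phi_i|\le C .
\]

Since $F_{H_i}$ is bounded, $W_i$ has holomorphic frames on a smaller disc in which $H_i^{\pm1}$ is bounded in $L^p_2$ for some $p>2$, and so in $C^1$. Cauchy's estimate then bounds $\partial_{H_i}\Phi_i$. All the terms in \eqref{eq:curv} are now bounded with respect to $\omega$, and the coefficient of $\theta\wedge\bar\theta$ is $O(\ep)$. Part (2) follows from Proposition \ref{prop:reduce}.

For part (3), apply Uhlenbeck's weak compactness theorem \cite{Uhl} on an exhaustion of $X\setminus\pi^{-1}(Z)$, using (2). Modulo gauge, a subsequence converges weakly in $L^p_{1,loc}$ for all $p<\infty$, and hence locally uniformly. The limit is integrable. Fix $b\notin Z$. By Step 2 of Proposition \ref{prop:reduce}, the restrictions $A_i|_{X_b}$ converge modulo gauge to the flat connection whose line bundle summands are the points of $\lim\Theta(E_i)\cap J_b=\Theta\cap J_b$. So the restriction of the limit to $X_b$ is gauge equivalent to this flat connection. \qed

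\begin{thebibliography}{99}

\bibitem{Ati} M. F. Atiyah, \emph{Vector bundles over an elliptic curve}, Proc. London Math. Soc. 7 (1957).

\bibitem{BJSV} M. Bershadsky, A. Johansen, V. Sadov and C. Vafa, \emph{Topological reduction of 4D SYM to 2D $\sigma$-models}, Nuclear Phys. B 448 (1995).

\bibitem{Chen} J. Chen, \emph{Convergence of anti-self-dual connections on $SU(n)$-bundles over product of two Riemann surfaces}, Comm. Math. Phys. 196 (1998).

\bibitem{CDMZ} P. Corvaja, J. Demeio, D. Masser and U. Zannier, \emph{On the torsion values for sections of an elliptic scheme}, J. Reine Angew. Math. 782 (2022).

\bibitem{DJ} V. Datar and A. Jacob, \emph{Hermitian--Yang--Mills connections on collapsing elliptically fibered K3 surfaces}, J. Geom. Anal. 32 (2022).

\bibitem{DJZ} V. Datar, A. Jacob and Y. Zhang, \emph{Adiabatic limits of anti-self-dual connections on collapsed K3 surfaces}, J. Differential Geom. 118 (2021).

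\bibitem{Don85} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).

\bibitem{Don92} S. K. Donaldson, \emph{Boundary value problems for Yang--Mills fields}, J. Geom. Phys. 8 (1992).

\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford, 1990.

\bibitem{DS} S. Dostoglou and D. Salamon, \emph{Self-dual instantons and holomorphic curves}, Ann. of Math. 139 (1994).

\bibitem{Fri} R. Friedman, \emph{Algebraic surfaces and holomorphic vector bundles}, Springer, 1998.

\bibitem{FMW} R. Friedman, J. Morgan and E. Witten, \emph{Vector bundles over elliptic fibrations}, J. Algebraic Geom. 8 (1999).

\bibitem{Fuk} K. Fukaya, \emph{Multivalued Morse theory, asymptotic analysis and mirror symmetry}, Proc. Sympos. Pure Math. 73 (2005).

\bibitem{GV} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

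\bibitem{GTZ} M. Gross, V. Tosatti and Y. Zhang, \emph{Collapsing of abelian fibered Calabi--Yau manifolds}, Duke Math. J. 162 (2013).

\bibitem{GW} M. Gross and P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).

\bibitem{HT} H.-J. Hein and V. Tosatti, \emph{Remarks on the collapsing of torus fibered Calabi--Yau manifolds}, Bull. London Math. Soc. 47 (2015).

\bibitem{Lan} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{LM} Q. Li and T. Mochizuki, \emph{Complete solutions of Toda equations and cyclic Higgs bundles over non-compact surfaces}, arXiv:2010.05401.

\bibitem{Moc14} T. Mochizuki, \emph{Asymptotic behaviour and the Nahm transform of doubly periodic instantons with square integrable curvature}, Geom. Topol. 18 (2014).

\bibitem{Moc16} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. 9 (2016).

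\bibitem{Nish} T. Nishinou, \emph{Convergence of adiabatic family of anti-self-dual connections on products of Riemann surfaces}, J. Math. Phys. 51 (2010).

\bibitem{Rade} J. R\aa de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).

\bibitem{SW} B. Sibley and R. A. Wentworth, \emph{Analytic cycles, Bott--Chern forms, and singular sets for the Yang--Mills flow on K\"ahler manifolds}, Adv. Math. 279 (2015).

\bibitem{Sim88} C. Simpson, \emph{Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Sim90} C. Simpson, \emph{Harmonic bundles on noncompact curves}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Uhl} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).

\end{thebibliography}
\end{document}
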